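\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\GKdim}{GKdim}
\newcommand{\op}{\mathrm{op}}
\newcommand{\kk}{\Bbbk}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Db}{\mathbf{D}^{\mathrm b}}
\newcommand{\Dbf}{\mathbf{D}^{\mathrm b}_{\mathrm f}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Lot}{\otimes^{\mathrm L}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
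\newtheorem{rk}[thm]{Remark}

\begin{document}

\title[Existence of rigid dualizing complexes]{Existence of rigid dualizing complexes:\\
Ore extensions and affine noetherian PI algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an algebra over a field $\kk$ whose enveloping algebra is
noetherian. We give a necessary and sufficient condition for $A$ to
have a rigid dualizing complex. It involves no grading or filtration,
and when it holds the rigid dualizing complex is the Hochschild chain
complex of $A$ with coefficients in $\End_\kk(A)$. We deduce that
existence is preserved by Ore extensions and by finite homomorphisms,
and that it depends only on the minimal prime factors. As an
application, every affine noetherian PI algebra has an Auslander rigid
dualizing complex.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

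Rigid dualizing complexes were introduced by Van den Bergh
\cite{VdB1}, building on work of Yekutieli \cite{Ye}. They are the
noncommutative form of Grothendieck's canonical dualizing complexes.
The twisted Calabi-Yau property is their simplest instance: a
noetherian homologically smooth algebra $A$ is twisted Calabi-Yau of
dimension $d$, with Nakayama automorphism $\nu$, exactly when
${}^\nu\!A[d]$ is a rigid dualizing complex. A rigid dualizing complex
is unique if it exists. The basic problem is existence.

For connected graded algebras, Van den Bergh proved that a balanced
dualizing complex exists if and only if the $\chi$-condition holds and
local cohomology has finite dimension, on both sides, and that such a
complex is rigid \cite{VdB1}. Most existence results for ungraded
algebras reduce to this theorem by means of a noetherian connected
filtration \cite{VdB1,YZ1,YZ2}. In the absence of a filtration,
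existence has mostly been proved in situations where the answer is a
shift of an invertible bimodule. Brown and Zhang did this for
Artin-Schelter Gorenstein Hopf algebras \cite{BZ}. Liu, Wang and Wu did
it for Ore extensions of twisted Calabi-Yau algebras \cite{LWW}.

The limits of the filtration method already appear for affine
noetherian PI algebras. Those which are finite over their centers are
covered by \cite{YZ1}, but Stafford and Zhang constructed affine
noetherian PI algebras with no suitable filtration \cite{SZ}. To our
knowledge it has remained open whether every affine noetherian PI
algebra has a dualizing complex, rigid or not.

We prove an existence theorem in which no filtration occurs. The role
of graded local duality is played by the functor
\[
  \DD_AM=A\Lot_{A^e}\Hom_\kk(M,A)
\]
from left $A$-modules to complexes of right $A$-modules. The following
is Theorem \ref{thm:criterion}.

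\begin{thm}\label{Thm1}
Let $A$ be an algebra over a field $\kk$ with $A^e$ noetherian. Then
$A$ has a rigid dualizing complex if and only if there is an integer
$n$ such that every finitely generated left $A$-module $M$ satisfies
the following conditions, and likewise on the right.
\begin{enumerate}
\item[(D1)] The natural map
$\DD_AM\otimes_\kk V\to A\Lot_{A^e}\Hom_\kk(M,A\otimes_\kk V)$ is an
isomorphism for every vector space $V$.
\item[(D2)] $H_i(\DD_AM)=0$ for $i>n$.
\item[(D3)] There is some isomorphism $\DD_{A^{\op}}\DD_AM\cong M$ in
$\D(A)$.
\end{enumerate}
In this case the rigid dualizing complex is
$R_A=A\Lot_{A^e}\End_\kk(A)$.
\end{thm}

Two features make this criterion usable. The conditions need only be
checked on a generating class of modules. Moreover $\DD_AM$, like local
cohomology, is unchanged by a finite change of rings. They lead to the
next result (Theorems \ref{thm:ascent}, \ref{thm:glue} and
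\ref{thm:ore}). A homomorphism $A\to B$ is called \emph{finite} if $B$
is finitely generated over $A$ on each side.

\begin{thm}\label{Thm2}
Let $A$ be an algebra with $A^e$ noetherian.
\begin{enumerate}
\item If $A$ has a rigid dualizing complex, then so does every Ore
extension $E=A[x;\sigma,\delta]$ with $\sigma$ an automorphism, and
$R_E\cong R_A^{\,\sigma}\otimes_AE[1]$ in $\D(A\otimes E^{\op})$.
\item If $A$ has a rigid dualizing complex and $A\to B$ is finite, then
$B$ has one.
\item $A$ has a rigid dualizing complex if and only if $A/\mathfrak p$
has one for every minimal prime $\mathfrak p$.
\item Let $A\subseteq B$ be a finite extension and $I$ a common ideal
of $A$ and $B$. If $B$ and $A/I$ have rigid dualizing complexes, then
so does $A$.
\end{enumerate}
\end{thm}

Part (1) carries the theorem of \cite{LWW} over to algebras which need
be neither smooth nor Gorenstein. Parts (2)--(4) settle the PI problem
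(Theorem \ref{thm:PI} and Corollary \ref{cor:PIduality}).

\begin{thm}\label{Thm3}
Every affine noetherian PI algebra $A$ over a field has a rigid
dualizing complex. This complex is Auslander, and its canonical
dimension is the Krull dimension. If the field is perfect and $A$ has
finite global dimension, then $R_A$ is a two-sided tilting complex and
$A$ satisfies Van den Bergh duality with respect to it.
\end{thm}

For commutative algebras essentially of finite type, the formula for
$R_A$ is due to Avramov, Iyengar, Lipman and Nayak \cite{AILN}; see also
\cite{ILN}. Shaul used rigid dualizing complexes to obtain reduction
formulas of this kind for algebras finite over their centers \cite{Sh}.
In those settings the dualizing complex is known to exist beforehand,
whereas here the formula is used to construct it. Our handling of
unbounded complexes of projective modules is guided by the description
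of their compact objects by J\o rgensen \cite{Jo} and Neeman \cite{Ne}.

Section \ref{sec:prelim} collects definitions and the results that we
quote. Section \ref{sec:criterion} studies the functor $\DD_A$ and
proves Theorem \ref{Thm1}. Theorem \ref{Thm2} is proved in Section
\ref{sec:preserve}. Section \ref{sec:app} contains Theorem \ref{Thm3},
together with applications to crossed products and to the left-right
symmetry of finiteness.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rigid dualizing complexes}
We work over a field $\kk$, and $\otimes$, $\Hom$ without subscripts
are taken over $\kk$. Modules are left modules, and right $A$-modules
are regarded as $A^{\op}$-modules. Bimodules are modules over
$A^e=A\otimes A^{\op}$. Noetherian means left and right noetherian. If
$A^e$ is noetherian, then so is $A$. For automorphisms $\nu,\sigma$ of
$A$ and a bimodule $Y$, we write ${}^\nu Y^\sigma$ for $Y$ with the
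action $a\cdot y\cdot b=\nu(a)y\sigma(b)$. One-sided modules are twisted
in the same way.

If $Y$ and $Y'$ are bimodules, the \emph{outer} structure on
$Y\otimes Y'$ consists of the left action on $Y$ and the right action on
$Y'$. The other two actions form the \emph{inner} structure. In
$\Hom_{A^e}(-,Y\otimes Y')$ we use the outer structure, unless we say
otherwise, and the result is a bimodule through the inner one.

\begin{defn}[\cite{Ye,VdB1}]
Let $A$ be noetherian. A bounded complex $K$ of bimodules is
\emph{dualizing} if
\begin{enumerate}
\item it has finitely generated cohomology and finite injective
dimension on each side;
\item the canonical morphisms $A\to\RHom_A(K,K)$ and
$A\to\RHom_{A^{\op}}(K,K)$ are isomorphisms.
\end{enumerate}
It is \emph{rigid} if moreover $K\cong\RHom_{A^e}(A,K\otimes K)$ in
$\D(A^e)$.
\end{defn}

If $K$ is dualizing, then $\RHom_A(-,K)$ and $\RHom_{A^{\op}}(-,K)$ are
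inverse dualities between the bounded derived categories with finitely
generated cohomology, $\Dbf(A)$ and $\Dbf(A^{\op})$. A rigid dualizing
complex is unique up to isomorphism \cite[Proposition 8.2]{VdB1}, and we
denote it by $R_A$. For $O=\kk[t_1,\dots,t_n]$ one has $R_O=O[n]$.

Following \cite{YZ1}, $K$ is \emph{Auslander} if, for every finitely
generated module $M$ and every submodule $N\subseteq\Ext^q_A(M,K)$, one
has $\Ext^p_{A^{\op}}(N,K)=0$ for $p<q$, and the same holds with the
sides exchanged. The \emph{canonical dimension} of $M$ is
$\Cdim M=-\min\{q\mid\Ext^q_A(M,K)\ne0\}$.

An algebra is \emph{homologically smooth} if it has a finite resolution
by finitely generated projective bimodules. It is \emph{$\nu$-twisted
Calabi-Yau} of dimension $d$ if in addition
$\RHom_{A^e}(A,A\otimes A)\cong A^\nu[-d]$.

\subsection{Ore extensions}
In an Ore extension $E=A[x;\sigma,\delta]$ we have
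$xa=\sigma(a)x+\delta(a)$. We always take $\sigma$ to be a $\kk$-algebra
automorphism and $\delta$ to be $\kk$-linear. Then the powers of $x$
form a basis of $E$ over $A$ on each side, and
$E^{\op}=A^{\op}[x;\sigma^{-1},-\delta\sigma^{-1}]$. In particular $E^e$
is noetherian if $A^e$ is. By \cite[Lemma 2.1]{LWW} there is an exact
sequence of $E$-bimodules
\begin{equation}\label{eq:ore}
0\longrightarrow E\otimes_A{}^{\sigma^{-1}}\!E\xrightarrow{\ \rho\ }
E\otimes_AE\longrightarrow E\longrightarrow0,
\qquad \rho(e\otimes e')=ex\otimes e'-e\otimes xe'.
\end{equation}
It splits as a sequence of left modules and as a sequence of right
modules.

\subsection{Affine noetherian PI algebras}\label{subsec:PI}
Affine means finitely generated as a $\kk$-algebra. We use the
following standard facts about an affine noetherian PI algebra $A$.
\begin{enumerate}
\item[(P1)] Suppose that $A$ is prime, and let $T\supseteq A$ be its
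trace ring. Then $T$ is generated as an $A$-module by finitely many
central elements, $T$ is a finite module over a central affine
subalgebra, and $A$ and $T$ have a nonzero common ideal
\cite[\S13.9]{MR}. By Noether normalization, $T$ is a finite module over
a central polynomial subalgebra in $\GKdim A$ variables.
\item[(P2)] If $A$ is prime, its classical Krull dimension is
$\GKdim A$. Simple $A$-modules are always finite-dimensional
\cite[\S13.10]{MR}.
\item[(P3)] $A$ is fully bounded. Hence every finitely generated module
has a finite filtration whose factors are isomorphic to nonzero left
ideals of prime factor rings of $A$ \cite[Chapter 9]{GW}.
\end{enumerate}
Since $A$ is fully bounded, the Krull dimension $\Kdim M$ of a finitely
generated module is the classical Krull dimension of $A/\ann M$. In a
short exact sequence, the Krull dimension of the middle term is the
maximum of the other two. We put $\Kdim 0=-\infty$.

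\subsection{Notations}
For a complex $C$ we write $C_i=C^{-i}$ and $H_i(C)=H^{-i}(C)$. If $C$
is a complex of left or of right $A$-modules, $C^\vee$ is its termwise
dual into $A$. We shall use the following theorem
\cite[Remark 2.15 and Theorem 8.6]{Ne}; see also \cite{BG}.

\begin{lem}\label{lem:pure}
An acyclic complex of projective modules whose modules of cycles are
flat is contractible.
\end{lem}

\section{Hochschild homology with coefficients in linear maps}
\label{sec:criterion}

Let $M$ and $L$ be $A$-modules. Then $\Hom(M,L)$ is a bimodule by
$(afb)(m)=af(bm)$. Choose a projective bimodule resolution $P\to A$ and
put
\[
  \Phi_A(M,L)=P\otimes_{A^e}\Hom(M,L),\qquad \DD_AM=\Phi_A(M,A).
\]
A different choice of $P$ changes these complexes by a natural homotopy
equivalence. They are termwise exact in $M$ and $L$, and we extend them
to bounded complexes $M$ by taking total complexes. Since they are
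functorial at the level of complexes, they inherit any further action
on $M$ or $L$. Thus $\DD_AM$ is a complex of right modules, and it is a
complex of bimodules if $M$ is. We obtain a contravariant triangulated
functor $\DD_A\colon\Db(A)\to\D(A^{\op})$.

\begin{defn}
A bounded complex $M$ is \emph{admissible} if it satisfies (D1), that
is, if the natural map $\DD_AM\otimes_AL\to\Phi_A(M,L)$ is a
quasi-isomorphism for every free module $L$.
\end{defn}

The admissible complexes form a thick subcategory of $\Db(A)$.

\begin{lem}\label{lem:change}
Let $A$ be noetherian, and let $A\to B$ be a homomorphism such that $B$
is finitely generated as a right $A$-module. For a bounded complex $M$
of $B$-modules and a free $A$-module $L$, the natural map of Hochschild
complexes
\[
  \Phi_A(M,L)\longrightarrow\Phi_B(M,B\otimes_AL)
\]
is a quasi-isomorphism. In particular $\DD_AM\cong\DD_BM$ in
$\D(A^{\op})$, and $M$ is admissible over $A$ if and only if it is
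admissible over $B$.
\end{lem}

\begin{proof}
We may assume that $M$ is a module. The $A$-$B$-bimodule $Y=\Hom(M,L)$
is, as a left $A$-module, a product of copies of $L$. It is therefore
flat. Since $B_A$ is finitely presented,
\[
  \Hom(M,B\otimes_AL)\cong B\otimes_AY\cong
  B^e\Lot_{A\otimes B^{\op}}Y .
\]
Also $B\cong A\Lot_{A^e}(A\otimes B^{\op})$ as a right
$A\otimes B^{\op}$-module. Hence
\[
  A\Lot_{A^e}Y\cong B\Lot_{A\otimes B^{\op}}Y
  \cong B\Lot_{B^e}\Hom(M,B\otimes_AL),
\]
and the composite is the natural map. The last assertions follow from
naturality in $L$.
\end{proof}

For the rest of this section $A^e$ is noetherian, and we take the terms
of $P$ to be finitely generated. Put
\[
  G=\Hom_{A^e}(P,A\otimes A).
\]
This is a complex of finitely generated projective bimodules in
cohomological degrees $\ge0$, and
$P\otimes_{A^e}Y\cong\Hom_{A^e}(G,Y)$ for every bimodule $Y$. For left
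modules $M,L$ and a right module $N$, we get natural isomorphisms of
complexes
\begin{equation}\label{eq:G}
  \Phi_A(M,L)\cong\Hom_A(G\otimes_AM,L),\qquad
  \Hom_{A^e}(P,M\otimes N)\cong N\otimes_AG\otimes_AM.
\end{equation}
The terms of $G\otimes_AM$ are projective left modules, usually of
infinite rank. We have $\DD_AM=(G\otimes_AM)^\vee$ and, symmetrically,
$\DD_{A^{\op}}N=(N\otimes_AG)^\vee$.

\begin{lem}\label{lem:compact}
Let $M$ be an admissible bounded complex.
\begin{enumerate}
\item Each $H_i(\DD_AM)$ is a finitely generated right module.
\item $G\otimes_AM$ is homotopy equivalent to a bounded below complex of
finitely generated projective left modules.
\item For every bounded complex $N$ of right modules there is a natural
isomorphism
\[
  \RHom_{A^e}(A,M\otimes N)\cong\RHom_{A^{\op}}(\DD_AM,N).
\]
It respects the remaining actions if $M$ or $N$ is a complex of
bimodules.
\end{enumerate}
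\end{lem}

\begin{proof}
Write $C=G\otimes_AM$, so that $\DD_AM=C^\vee$.

(1) The terms of $C^\vee$ are summands of products of copies of $A$, so
they are flat. For a module $L$ let $W(L)$ be the cone of
$C^\vee\otimes_AL\to\Hom_A(C,L)$. The functor $W$ is termwise exact, and
$W(L)$ is acyclic for free $L$. So $H_i(W(L))\cong H_{i-1}(W(L'))$ when
$L'$ is a syzygy of $L$. As $W(L)_i=0$ for $i\ll0$, independently of
$L$, every $W(L)$ is acyclic.

Apply this to the flat module $L=A^S$, where $S$ is a set. With
$H=H_i(C^\vee)$, we find that $H\otimes_AA^S\to H^S$ is bijective. Take
$S=H$ and write the element $(h)_{h\in H}$ as the image of a finite sum
$\sum h_j\otimes a_j$. Then the $h_j$ generate $H$.

(2) By (1) there is a quasi-isomorphism $Q\to C^\vee$, where $Q$ is a
bounded above complex of finitely generated free right modules. Let $Z$
be the cone of the adjoint map $C\to Q^\vee$. For projective $L$, the
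induced map $\Hom_A(Q^\vee,L)\to\Hom_A(C,L)$ is the composite of the
quasi-isomorphisms
\[
  Q\otimes_AL\longrightarrow C^\vee\otimes_AL\longrightarrow\Hom_A(C,L).
\]
Thus $Z$ is a bounded below complex of projectives, and $\Hom_A(Z,L)$ is
acyclic for every projective $L$. Let $Z^m$ be its first nonzero term.
Taking $L=Z^m$ shows that $Z^m\to Z^{m+1}$ is a split injection. So $Z$
is the direct sum of the contractible complex $Z^m\xrightarrow{1}Z^m$
and a complex with the same properties which vanishes in degrees
$\le m$. Repeating the argument shows that $Z$ is contractible.

(3) Let $N\to J$ be a bounded below injective resolution. If $N$ is a
complex of bimodules, take $J$ injective over $A^e$; its terms are then
injective right modules as well. Consider the natural map
\[
  \Hom_{A^e}(P,M\otimes J)\cong J\otimes_AC\longrightarrow
  \Hom_{A^{\op}}(C^\vee,J),\qquad
  j\otimes c\longmapsto\bigl(\varphi\mapsto\pm j\varphi(c)\bigr).
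\]
It commutes with all remaining actions. To check that it is a
quasi-isomorphism we may forget these actions and replace $C$ by the
homotopy equivalent complex $Q^\vee$. The map then becomes an
isomorphism, since $J$ and $Q^\vee$ are bounded below.
\end{proof}

\begin{prop}\label{prop:R}
Suppose that all finitely generated left and right $A$-modules satisfy
\textup{(D1)} and \textup{(D2)}, for a fixed $n$. Then $\DD_AA$ is
quasi-isomorphic to a bounded complex $R$ of bimodules with the
following properties.
\begin{enumerate}
\item $\DD_A\cong\RHom_A(-,R)$ and
$\DD_{A^{\op}}\cong\RHom_{A^{\op}}(-,R)$ on bounded complexes.
\item $R$ has finitely generated cohomology and finite injective
dimension on each side.
\item If $R$ is dualizing, then it is rigid.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $n\ge0$. Put $X=\DD_AA=\Hom_A(G,A)$. By \eqref{eq:G},
$\DD_AM=\Hom_A(M,X)$. As a left module, each $X_i$ is a summand of a
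finite sum of copies of the coinduced module $\Hom(A_A,A)$. So $X_i$ is
injective.

Let $Z_i$ and $B_i$ be the cycles and the boundaries in $X_i$. By (D2)
for $M=A$, we have $Z_i=B_i$ for $i>n$. For such $i$ and every finitely
generated $M$, the sequence $0\to Z_{i+1}\to X_{i+1}\to Z_i\to0$ gives
\[
  \Ext^1_A(M,Z_{i+1})\cong H_i(\Hom_A(M,X))=0 .
\]
By Baer's criterion $Z_{i+1}$ is injective. These sequences therefore
split, so $Z_{n+1}$ is injective, and so is
$B_n\cong X_{n+1}/Z_{n+1}$. It follows that
\[
  R=(X_n/B_n\to X_{n-1}\to\dots\to X_0)
\]
is a bounded complex of bimodules which are injective on the left, and
that $X\to R$ is a homotopy equivalence of complexes of left modules.
Hence
\begin{equation}\label{eq:represent}
  \DD_AM\cong\RHom_A(M,R)
\end{equation}
for all bounded $M$. If $M$ is a complex of bimodules, this holds in
$\D(A^e)$. By Lemma \ref{lem:compact}(1), the cohomology of $R$ is
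finitely generated on the right.

The same argument applies to
$X'=\DD_{A^{\op}}A=\Hom_{A^{\op}}(G,A)$, with the sides exchanged. So
(1) and (2) follow once we know that $X\cong X'$ in $\D(A^e)$. Consider
the complex of bimodules
\[
  U=\Hom_{A^e}(G\otimes_AG,A\otimes A)
  \cong\Hom_{A^e}\bigl(G,\Hom_A(G,A\otimes A)\bigr)
  \cong P\otimes_{A^e}\Hom_A(G,A\otimes A).
\]
By (D1), the map $X\otimes A\to\Hom_A(G,A\otimes A)$ is a
quasi-isomorphism, and it respects all four actions of $A$. The functor
$P\otimes_{A^e}-$ uses the outer structure of $X\otimes A$, and the
bimodule structure of $U$ corresponds to the inner one. Thus
\[
  U\cong A\Lot_{A^e}(X\otimes A)\cong A\Lot_AX\cong X
  \quad\text{in }\D(A^e).
\]
On the other hand, $U\cong P\otimes_{A^e}\Hom_{A^{\op}}(G,A\otimes A)$.
Condition (D1) on the right gives in the same way
$U\cong A\Lot_{A^e}(A\otimes X')\cong X'$.

Finally, suppose that $R$ is dualizing. Then $\DD_AR\cong A$ in
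$\D(A^e)$ by \eqref{eq:represent}. The complex $R$ is admissible because
its cohomology modules are. Lemma \ref{lem:compact}(3) gives
\[
  \RHom_{A^e}(A,R\otimes R)\cong\RHom_{A^{\op}}(\DD_AR,R)\cong R
  \quad\text{in }\D(A^e).\qedhere
\]
\end{proof}

In the situation of Proposition \ref{prop:R}, the functors $\DD_A$ and
$\DD_{A^{\op}}$ exchange $\Dbf(A)$ and $\Dbf(A^{\op})$. By part (1) they
are adjoint on the right, with biduality morphisms
\[
  \eta_M\colon M\to\DD_{A^{\op}}\DD_AM,\qquad
  \eta_N\colon N\to\DD_A\DD_{A^{\op}}N .
\]
These satisfy the triangle identities
\begin{equation}\label{eq:triangle}
  \DD_A(\eta_M)\circ\eta_{\DD_AM}=1,\qquad
  \DD_{A^{\op}}(\eta_N)\circ\eta_{\DD_{A^{\op}}N}=1 .
\end{equation}
We shall combine them with the fact that a split injection between
isomorphic noetherian modules is bijective.

\begin{prop}\label{prop:necessary}
Suppose that $A$ has a rigid dualizing complex $K$. Then every
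$M\in\Dbf(A)$ is admissible, and $\DD_AM\cong\RHom_A(M,K)$ in
$\D(A^{\op})$.
\end{prop}

\begin{proof}
Write $(-)^\dagger$ for either of the dualities defined by $K$, and let
$N\in\Dbf(A^{\op})$. Resolve $M^\dagger$ and $N^\dagger$ by finitely
generated free modules. Biduality then gives
\[
  M\otimes N\cong\RHom_{A^e}(N^\dagger\otimes M^\dagger,K\otimes K),
\]
where the right side is formed with the inner structure on $K\otimes K$.
Apply $\RHom_{A^e}(A,-)$, exchange the two Hom functors and use
rigidity. We obtain, naturally in $N$,
\[
  \RHom_{A^e}(A,M\otimes N)\cong\RHom_{A^e}(N^\dagger\otimes M^\dagger,K)
  \cong\RHom_{A^{\op}}(M^\dagger,N).
\]
Put $C=G\otimes_AM$ and represent $M^\dagger$ by a bounded complex. By
\eqref{eq:G} and Yoneda's lemma, there is a class
$\xi\in H^0(M^\dagger\otimes_AC)$ such that
\begin{equation}\label{eq:yoneda}
  \Hom_{\D(A^{\op})}(M^\dagger,N)\longrightarrow H^0(N\otimes_AC),
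  \qquad g\longmapsto g_*\xi,
\end{equation}
is bijective for every bounded complex $N$ with finitely generated
cohomology.

Let $Q\to M^\dagger$ be a resolution by a bounded above complex of
finitely generated free modules. Each quotient $C/C^{>j}$ is a bounded
complex of projectives, so
$Q\otimes_AC/C^{>j}\to M^\dagger\otimes_AC/C^{>j}$ is a
quasi-isomorphism. Both towers have surjective transition maps. Passing
to the limit over $j$ gives a quasi-isomorphism
\[
  \Hom_A(Q^\vee,C)\longrightarrow M^\dagger\otimes_AC .
\]
Thus $\xi$ is represented by a chain map $\varphi\colon Q^\vee\to C$.
The map \eqref{eq:yoneda} is then induced by
\[
  1\otimes\varphi\colon\Hom_{A^{\op}}(Q,N)=N\otimes_AQ^\vee
  \longrightarrow N\otimes_AC .
\]
Taking for $N$ all shifts of finitely generated modules, we see that
$\cone(\varphi)$ is acyclic and remains so after tensoring with any
finitely generated right module. Its cycles are therefore flat. By Lemma
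\ref{lem:pure}, $\varphi$ is a homotopy equivalence.

Consequently $\Phi_A(M,L)=\Hom_A(C,L)$ is homotopy equivalent to
$Q\otimes_AL$, naturally in $L$. Both assertions follow.
\end{proof}

Call a class $\mathcal S$ of finitely generated modules
\emph{generating} if every finitely generated module is obtained from
$\mathcal S$ in finitely many steps by taking extensions, direct
summands and cokernels of injective maps.

\begin{thm}\label{thm:criterion}
Let $A^e$ be noetherian. The following are equivalent.
\begin{enumerate}
\item $A$ has a rigid dualizing complex.
\item For some $n$, all finitely generated left and right modules
satisfy \textup{(D1)--(D3)}.
\item For some $n$, there are generating classes of left modules and of
right modules whose members satisfy \textup{(D1)--(D3)}.
\end{enumerate}
If they hold, then $R_A\cong\DD_AA$ in $\D(A^e)$ and
$\DD_A\cong\RHom_A(-,R_A)$.
\end{thm}

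\begin{proof}
Assume (1), and apply Proposition \ref{prop:necessary} to $A$ and to
$A^{\op}$. This gives (D1) and (D3). It also gives (D2), for any $n$
such that $R_A$ has no cohomology in degrees $<-n$. So (1) implies (2).
Clearly (2) implies (3).

Assume (3). Condition (D1) passes to all finitely generated modules. An
exact sequence $0\to M'\to M\to M''\to0$ gives exact sequences
\begin{equation}\label{eq:les}
  H_{i+1}(\DD_AM')\to H_i(\DD_AM'')\to H_i(\DD_AM)\to H_i(\DD_AM')
  \to H_{i-1}(\DD_AM'').
\end{equation}
So (D2) passes, with the same $n$, to extensions and to cokernels of
injections, and hence to all finitely generated modules. The same holds
on the right. Let $R$ be the complex of Proposition \ref{prop:R}.

Let $M$ satisfy (D3). Then $M$ is isomorphic to an object of the form
$\DD_{A^{\op}}N$, so $\eta_M$ is a split monomorphism by
\eqref{eq:triangle}. Its source and target are isomorphic and have
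noetherian cohomology. Therefore $\eta_M$ is an isomorphism. The objects
on which $\eta$ is invertible form a thick subcategory, so $\eta$ is
invertible on $\Dbf(A)$. Likewise it is invertible on $\Dbf(A^{\op})$.
Evaluating at $A$ on each side shows that $R$ is dualizing. It is rigid
by Proposition \ref{prop:R}(3). This proves (1) and the last assertion.
\end{proof}

\section{Finite maps and Ore extensions preserve rigid dualizing complexes}
\label{sec:preserve}

We begin with finite homomorphisms, and then use the sequence
\eqref{eq:ore} to treat Ore extensions.

\begin{thm}\label{thm:ascent}
Let $A\to B$ be a finite homomorphism. Suppose that $A^e$ is noetherian
and that $A$ has a rigid dualizing complex. Then $B^e$ is noetherian,
$B$ has a rigid dualizing complex, and $R_B\cong\RHom_A(B,R_A)$ in
$\D(B\otimes A^{\op})$.
\end{thm}

\begin{proof}
The homomorphism $A^e\to B^e$ is finite, so $B^e$ is noetherian. By
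Lemma \ref{lem:change} and Theorem \ref{thm:criterion}, finitely
generated left and right $B$-modules satisfy (D1) and (D2). Thus
Proposition \ref{prop:R} applies to $B$.

Let $M\in\Dbf(B)$ and $N=\DD_BM$. By Lemma \ref{lem:change},
\[
  \DD_B\DD_{B^{\op}}N\cong\DD_A\DD_{A^{\op}}N\cong N
  \quad\text{in }\D(A^{\op}).
\]
The cohomology of $N$ is noetherian over $A$, so the split monomorphism
$\eta_N$ is an isomorphism. By \eqref{eq:triangle}, so is
$\DD_B(\eta_M)$. The cone $Z$ of $\eta_M$ therefore satisfies
$\DD_AZ\cong\DD_BZ=0$. Since $\DD_A$ is a duality on $\Dbf(A)$, we get
$Z=0$. This proves (D3) on the left, and the right side is symmetric.
Finally $R_B\cong\DD_BB\cong\DD_AB\cong\RHom_A(B,R_A)$.
\end{proof}

\begin{thm}\label{thm:glue}
Let $A^e$ be noetherian. Then $A$ has a rigid dualizing complex in each
of the following cases.
\begin{enumerate}
\item $A/\mathfrak p$ has one for every minimal prime $\mathfrak p$.
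\item There are a finite extension $A\subseteq B$ and a common ideal $I$
of $A$ and $B$ such that $B$ and $A/I$ have one.
\item There is a finite extension $A\subseteq B$ such that $B$ has one
and $A$ is a direct summand of $B$ as an $A$-bimodule.
\end{enumerate}
\end{thm}

\begin{proof}
In each case we are given finitely many finite homomorphisms
$A\to B_\lambda$ to algebras with rigid dualizing complexes. Let
$\mathcal S$ be the class of restrictions to $A$ of finitely generated
$B_\lambda$-modules. By Theorem \ref{thm:criterion} for the $B_\lambda$,
and Lemma \ref{lem:change} on both sides, the members of $\mathcal S$
satisfy (D1)--(D3) over $A$ with a common $n$. The hypotheses are
left-right symmetric, so it remains to show that $\mathcal S$ is
generating. Let $M$ be a finitely generated $A$-module.

In case (1), some product of minimal primes is zero. So $M$ has a finite
filtration with factors in $\mathcal S$. In case (2), use the exact
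sequence
\[
  0\to\Tor_1^A(A/I,M)\to I\otimes_AM\to M\to M/IM\to0 .
\]
Its outer terms are finitely generated $A/I$-modules, and $I\otimes_AM$
is a finitely generated $B$-module. In case (3), $M$ is a direct summand
of $B\otimes_AM$.
\end{proof}

For Ore extensions we need to compute homology with coefficients in a
coinduced module.

\begin{lem}\label{lem:coinduced}
Let $\Lambda$ be noetherian and $\Gamma=\Lambda[x;\tau,\partial]$. Let
$Z$ be a right $\Gamma$-module which is finitely generated over
$\Lambda$. For every $\Lambda$-module $X$,
\[
  Z\Lot_\Gamma\Hom_\Lambda(\Gamma,X)\cong
  Z\Lot_\Lambda{}^{\tau^{-1}}\!X\,[1],
\]
by a chain of quasi-isomorphisms which is natural in $X$.
\end{lem}

\begin{proof}
Put $Y=\Hom_\Lambda(\Gamma,X)$, with
$(\gamma y)(\gamma')=y(\gamma'\gamma)$, and let $F\to Z$ be a projective
resolution over $\Gamma$. From \eqref{eq:ore} we get an exact sequence
of complexes
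\[
  0\to F\otimes_\Lambda{}^{\tau^{-1}}Y\xrightarrow{\ \rho\ }
  F\otimes_\Lambda Y\to F\otimes_\Gamma Y\to0,\qquad
  \rho(f\otimes y)=fx\otimes y-f\otimes xy .
\]
So $\cone(\rho)$ computes the left side of the assertion.

Let $Y^j$ be the $\Lambda$-submodule of maps vanishing on
$1,x,\dots,x^{j-1}$. Then $Y^0=Y$, $Y/Y^1\cong X$ and
$Y=\varprojlim Y/Y^j$. The action of $x$ sends $Y^{j+1}$ into $Y^j$ and
induces an isomorphism
\[
  {}^{\tau^{-1}}(Y^{j+1}/Y^{j+2})\cong Y^j/Y^{j+1}.
\]
Let $\rho'$ be the restriction of $\rho$ to
$F\otimes_\Lambda{}^{\tau^{-1}}Y^1$. The term $fx\otimes y$ does not
lower the filtration. Hence $\rho'$ induces isomorphisms
\[
  F\otimes_\Lambda{}^{\tau^{-1}}(Y^1/Y^{j+1})\cong
  F\otimes_\Lambda(Y/Y^j)\qquad(j\ge0).
\]

Over $\Lambda$, the complex $F$ is homotopy equivalent to a complex of
finitely generated projectives. So
$F\otimes_\Lambda Y\to\varprojlim F\otimes_\Lambda(Y/Y^j)$ is a homotopy
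equivalence, and likewise for ${}^{\tau^{-1}}Y^1$. It follows that
$\rho'$ is a quasi-isomorphism. Thus $\cone(\rho)$ is quasi-isomorphic
to
$\cone(\rho)/\cone(\rho')=F\otimes_\Lambda{}^{\tau^{-1}}\!X\,[1]$.
\end{proof}

\begin{thm}\label{thm:ore}
Suppose that $A^e$ is noetherian and that $A$ has a rigid dualizing
complex. Then $E=A[x;\sigma,\delta]$ has a rigid dualizing complex, and
\[
  R_E\cong R_A^{\,\sigma}\otimes_AE\,[1]
  \quad\text{in }\D(A\otimes E^{\op}).
\]
\end{thm}

\begin{proof}
The algebra $\Lambda=E\otimes A^{\op}$ is noetherian, and $\Gamma=E^e$
is an Ore extension of it with $\tau=1\otimes\sigma^{-1}$. The right
$\Gamma$-module $E$ is cyclic over $\Lambda$, and in fact
$E\cong A\Lot_{A^e}\Lambda$. For an $A$-module $M$ and an $E$-module
$L$,
\[
  \Hom(E\otimes_AM,L)\cong\Hom_\Lambda(\Gamma,\Hom(M,L)),\qquad
  {}^{\tau^{-1}}\!\Hom(M,L)=\Hom({}^\sigma\!M,L).
\]
Lemma \ref{lem:coinduced} therefore gives
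\begin{equation}\label{eq:PhiE}
  \Phi_E(E\otimes_AM,L)\cong\Phi_A({}^\sigma\!M,L)[1].
\end{equation}
This is natural in $M$ and $L$, so it holds for bounded complexes $M$.

Let $M\in\Dbf(A)$, and let $L$ be a free $E$-module. Then $L$ is free
over $A$, and ${}^\sigma\!M$ is admissible. Also
$\DD_A({}^\sigma\!M)\cong(\DD_AM)^\sigma$, by Lemma \ref{lem:change}
applied to $\sigma$. So the right side of \eqref{eq:PhiE} is
$(\DD_AM)^\sigma\otimes_AL\,[1]$, naturally in $L$. Hence $E\otimes_AM$
is admissible over $E$, and
\begin{equation}\label{eq:DE}
  \DD_E(E\otimes_AM)\cong(\DD_AM)^\sigma\otimes_AE\,[1]
  \quad\text{in }\D(E^{\op}).
\end{equation}
The same argument for $E^{\op}$ gives, for $N\in\Dbf(A^{\op})$,
\[
  \DD_{E^{\op}}(N\otimes_AE)\cong
  E\otimes_A\DD_{A^{\op}}(N^{\sigma^{-1}})\,[1].
\]
With $N=(\DD_AM)^\sigma[1]$ we obtain
\[
  \DD_{E^{\op}}\DD_E(E\otimes_AM)\cong
  E\otimes_A\DD_{A^{\op}}\DD_AM\cong E\otimes_AM .
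\]
So the modules induced from finitely generated $A$-modules satisfy
(D1)--(D3) over $E$, with $n+1$ in place of $n$.

We check that they form a generating class. Let $Y$ be a finitely
generated $E$-module. Choose a finitely generated $A$-submodule $Y_0$
which generates it, and put $Y_j=\sum_{i\le j}x^iY_0$ and $Y_{-1}=0$.
Multiplication by $x$ induces surjections
${}^{\sigma^{-1}}(Y_j/Y_{j-1})\to Y_{j+1}/Y_j$. As $Y_0$ is noetherian,
there is $m$ such that they are bijective for all $j>m$. By
\eqref{eq:ore}, $Y$ is resolved by
$\rho\colon E\otimes_A{}^{\sigma^{-1}}Y\to E\otimes_AY$. The induced map
\[
  E\otimes_A{}^{\sigma^{-1}}(Y/Y_m)\longrightarrow E\otimes_A(Y/Y_{m+1})
\]
is bijective, because its associated graded map is. Therefore
\[
  0\to E\otimes_A{}^{\sigma^{-1}}Y_m\to E\otimes_AY_{m+1}\to Y\to0
\]
is exact, as required.

The same holds for right modules, so Theorem \ref{thm:criterion} applies
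to $E$. The formula for $R_E$ is \eqref{eq:DE} with $M=A$. By
naturality, it respects the left $A$-action which comes from right
multiplication on $M$.
\end{proof}

\begin{rk}
If $A$ is $\nu$-twisted Calabi-Yau of dimension $d$, then
$R_A={}^\nu\!A[d]$, and the formula reads
$R_E\cong{}^{\sigma^{-1}\nu}\!E[d+1]$ in $\D(A\otimes E^{\op})$. This is
the relation between Nakayama automorphisms found in
\cite[Theorem 3.3]{LWW}. That theorem needs no noetherian hypothesis and
allows a commutative base ring.
\end{rk}

\section{Applications}\label{sec:app}

\subsection{Affine noetherian PI algebras}
The following lemma is known. We include the short argument.

\begin{lem}\label{lem:PIenv}
If $A$ is an affine noetherian PI algebra, then $A^e$ is noetherian.
\end{lem}

\begin{proof}
We show that $A\otimes C$ is noetherian for every noetherian algebra
$C$. Suppose first that $A$ is prime, with trace ring $T$. By (P1),
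$T\otimes C$ is a finite module over a polynomial ring over $C$, so it
is noetherian. It is also a finite normalizing extension of
$A\otimes C$. Hence $A\otimes C$ is noetherian \cite[\S10.1]{MR}.

In general, the left module $A$ has a finite filtration whose factors
are finitely generated modules over prime factor rings. Tensoring it
with $C$ shows that $A\otimes C$ is left noetherian. The right side is
symmetric.
\end{proof}

\begin{thm}\label{thm:PI}
Every affine noetherian PI algebra $A$ has a rigid dualizing complex. It
is Auslander, and $\Cdim M=\Kdim M$ for every nonzero finitely generated
left or right module $M$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:PIenv}, the results of Section \ref{sec:preserve}
apply to all factor rings of $A$. By noetherian induction, we may assume
that every proper factor ring of $A$ has a rigid dualizing complex. If
$A$ is not prime, it has one by Theorem \ref{thm:glue}(1). Suppose that
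$A$ is prime. Its trace ring $T$ is finite over a polynomial algebra, so
$T$ has a rigid dualizing complex by Theorem \ref{thm:ascent}. By (P1),
$A\subseteq T$ is a finite extension with a nonzero common ideal. So $A$
has a rigid dualizing complex by Theorem \ref{thm:glue}(2).

Recall that $H_i(\DD_AM)=\Ext_A^{-i}(M,R_A)$. We claim that every
finitely generated module $M$ satisfies
\begin{equation}\label{eq:dim}
  H_i(\DD_AM)=0\ \text{ for }i>\Kdim M,\qquad
  \Kdim H_i(\DD_AM)\le i\ \text{ for all }i .
\end{equation}
We use induction on $m=\Kdim M$, the zero module being trivial. By (P3)
and \eqref{eq:les}, we may assume that $M$ is a nonzero left ideal of a
prime factor ring $\bar A$ of dimension $m$. Let $T$ be the trace ring
of $\bar A$ and $I$ a nonzero common ideal. Let $O\subseteq T$ be a
central polynomial subalgebra in $m$ variables over which $T$ is finite.
Put $X=TM\subseteq T$. Then $IX\subseteq M$, so $\Kdim X/M<m$.

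By Lemma \ref{lem:change}, the right $A$-module $H=H_i(\DD_AX)$ is the
restriction of the right $T$-module $H_i(\DD_TX)$. The restriction of
the latter to $O$ is
\[
  H_i(\DD_OX)=\Ext^{m-i}_O(X,O).
\]
This module vanishes unless $0\le i\le m$, and it is killed by an ideal
$\mathfrak a$ of $O$ with $\dim O/\mathfrak a\le i$. Thus $A/\ann H$
embeds in a factor ring of $T/\mathfrak aT$, whose GK-dimension is at
most $i$. By (P2), $\Kdim H\le i$. Now \eqref{eq:dim} follows from the
exact sequence
\[
  H_i(\DD_AX)\longrightarrow H_i(\DD_AM)\longrightarrow
  H_{i-1}(\DD_A(X/M))
\]
and the induction hypothesis. By symmetry, \eqref{eq:dim} also holds for
right modules.

If $N\subseteq H_i(\DD_AM)$, then $\Kdim N\le i$. So
$H_j(\DD_{A^{\op}}N)=0$ for $j>i$. Together with its mirror image, this
is the Auslander condition.

Finally let $c=\Cdim M$. By \eqref{eq:dim}, $c\le\Kdim M$, and every
$H_i(\DD_AM)$ has Krull dimension at most $c$. By \eqref{eq:dim} for
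right modules, the same is true of every
$H_j(\DD_{A^{\op}}H_i(\DD_AM))$. The module $M\cong\DD_{A^{\op}}\DD_AM$
has a finite filtration by subquotients of these modules. Hence
$\Kdim M\le c$.
\end{proof}

\subsection{Van den Bergh duality}
For a twisted Calabi-Yau algebra, Hochschild homology and cohomology
determine each other \cite{VdB2}. The same argument works with $R_A$ in
place of the Nakayama bimodule.

\begin{prop}\label{prop:duality}
Suppose that $A$ is homologically smooth, that $A^e$ is noetherian, and
that $A$ has a rigid dualizing complex. Then $R_A$ is a two-sided
tilting complex with inverse $\RHom_{A^e}(A,A\otimes A)$. For every
bimodule $Y$ and every $i$,
\[
  H_i(A,Y)\cong H^{-i}(A,R_A\Lot_AY).
\]
\end{prop}

\begin{proof}
We may take $P$, and hence $G$, to be bounded. Apply Lemma
\ref{lem:compact}(3) to $(M,N)=(R_A,A)$ and to $(M,N)=(A,R_A)$. This
gives $G\otimes_AR_A\cong A\cong R_A\otimes_AG$ in $\D(A^e)$. Then
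\[
  \RHom_{A^e}(A,R_A\Lot_AY)\cong A\Lot_{A^e}(G\otimes_AR_A\Lot_AY)
  \cong A\Lot_{A^e}Y.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:PIduality}
Let $\kk$ be perfect, and let $A$ be an affine noetherian PI algebra of
finite global dimension. Then $A$ is homologically smooth and satisfies
the conclusions of Proposition \ref{prop:duality}.
\end{cor}

\begin{proof}
The algebra $A^e$ is affine and noetherian, and it is PI by Regev's
theorem. So its simple modules are finite-dimensional. As $\kk$ is
perfect, each of them is a direct summand of $S\otimes S'$ for a simple
left module $S$ and a simple right module $S'$. Its projective dimension
is therefore at most twice the global dimension of $A$. The global
dimension of a fully bounded noetherian ring is the supremum of the
projective dimensions of its simple modules \cite{Ra}. Hence $A^e$ has
finite global dimension, and $A$ is homologically smooth. Now apply
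Theorem \ref{thm:PI} and Proposition \ref{prop:duality}.
\end{proof}

\subsection{Iterated Ore extensions and crossed products}

\begin{cor}\label{cor:class}
Let $A$ be an affine noetherian PI algebra or, more generally, an
algebra with a rigid dualizing complex and with $A^e$ noetherian. Let
$B$ be an iterated Ore extension of $A$, or a crossed product of $A$ by
a polycyclic-by-finite group acting $\kk$-linearly. Then $B$, all its
factor rings, and all their finite extensions have rigid dualizing
complexes.
\end{cor}

\begin{proof}
A skew Laurent ring $A[x^{\pm1};\sigma]$ is the factor ring of
$A[x;\sigma][y;\sigma']$ by $xy-1$, where $\sigma'$ extends
$\sigma^{-1}$ and fixes $x$. A crossed product by a polycyclic-by-finite
group is a finite extension of an iterated skew Laurent ring. So the
assertion follows from Theorems \ref{thm:ascent}, \ref{thm:ore} and
\ref{thm:PI}.
\end{proof}

No local finiteness is required of the automorphisms and derivations. In
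particular these algebras may have exponential growth, and then they
have no noetherian connected filtration \cite{StZ}. We have not proved
that the complexes in Corollary \ref{cor:class} are Auslander.

\subsection{One-sided finiteness}
Lauritzen and Thomsen have applied bimodule duality to Artin's problem
on the left and right degrees of an extension of skew fields \cite{LT}.
Admissibility gives a result of the same kind for rings.

\begin{cor}
Let $A\to B$ be a homomorphism of algebras which have rigid dualizing
complexes and noetherian enveloping algebras. Then $B$ is finitely
generated as a right $A$-module if and only if it is finitely generated
as a left $A$-module.
\end{cor}

\begin{proof}
Represent $R_A$ by a bounded complex $R$. By Lemma
\ref{lem:compact}(3) and biduality, there is a natural isomorphism of
left modules $H^0(R\otimes_AG\otimes_AM)\cong M$ for finitely generated
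$M$. Both sides commute with filtered colimits, so it holds for every
module $M$.

Suppose that $B_A$ is finitely generated. The left module $B$ is
admissible over $B$, and hence over $A$ by Lemma \ref{lem:change}. By
Lemma \ref{lem:compact}(2), $G\otimes_AB$ is homotopy equivalent to a
bounded below complex $C$ of finitely generated projective $A$-modules.
The cohomology of $R$ is finitely generated on the left, so
$B\cong H^0(R\otimes_AC)$ is a finitely generated left $A$-module. The
converse is symmetric.
\end{proof}

\end{document}
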